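\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\cV}{\mathcal V}
\newcommand{\pp}{\mathsf p}
\newcommand{\dd}{\mathsf d}
\newcommand{\step}[2]{\smallskip\noindent{\bf Step #1: #2.}}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1.}}

\title{Sharp rates and all-time estimates for coaxial vortex rings\\ of the three dimensional Gross--Pitaevskii equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Jerrard and Smets proved that thin coaxial vortex rings of the Gross--Pitaevskii equation follow a Hamiltonian system, for a bounded number of leapfrogging periods and up to a negative power of $|\log\eps|$. We remove this logarithmic error under the same hypotheses. For reference data, the Jacobian is described to the optimal order $\eps$ during $c|\log\eps|$ periods. When the rings eventually separate, we prove estimates in the energy space that hold for all times, through and after the interaction. This answers a question of Jerrard and Smets.
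\end{abstract}

\section{Introduction}

We study axially symmetric solutions $u:\R^3\times\R\to\mathbb C$ of
\begin{equation}\tag{GP}
i\partial_tu-\Delta u=\eps^{-2}u(1-|u|^2)
\end{equation}
whose vorticity is carried by $n$ thin rings with a common axis. Throughout, $L=|\log\eps|$. Helmholtz predicted that two such rings in an ideal fluid may pass through each other again and again. Jerrard and Smets \cite{JS} established this leapfrogging motion for (GP). Their theorem applies to rings at mutual distances of order $L^{-1/2}$, holds for a bounded number of periods, and has an error $L^{-1+\alpha}$, $\alpha>0$. They left open whether rings that separate can be followed for all times, as sums of solitons can in one dimension \cite{MMT,BGS}.

In the plane, the motion law goes back to \cite{CJ,LX}, and Jerrard and Spirn \cite{JSp2} obtained errors polynomial in $\eps$ on logarithmic time scales. More recently, del Pino, Juneman and Musso \cite{dPJM} constructed particular planar solutions whose vortices are known up to $O(\eps^2L^2)$. With Wei \cite{dPJMW}, they constructed solutions that follow a single closed filament. Both constructions concern bounded time intervals. For the Euler equations, leapfrogging rings were constructed in \cite{DPMW} on bounded time intervals and in \cite{GHH} as time-periodic solutions, and sums of planar Lamb dipoles are stable for all times \cite{AJY}. We know of no earlier all-time stability result for several rings of (GP).

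\subsection{Reference vortex rings}

Let $\H=\{x=(r,z):r>0\}$ and $(r,z)^\perp=(-z,r)$. We identify axially symmetric functions, and fields without swirl, with functions on $\H$. The operators $\nabla$, $\dv$, $\Delta$ are those of $\R^3$, and $\nabla^\perp=(-\partial_z,\partial_r)$. The notations $\int$ and $\|\cdot\|_p$ refer to the measure $r\,dr\,dz$, unless $dr\,dz$ is written explicitly. With $(\alpha,\beta)={\rm Re}\,\alpha\bar\beta$, set
$$
j(u)=(iu,\nabla u),\quad Ju=\tfrac12(\partial_rj_z-\partial_zj_r),\quad e_\eps(u)=\frac{|\nabla u|^2}2+\frac{(1-|u|^2)^2}{4\eps^2},\quad E(u)=\int e_\eps(u).
$$
Equation (GP) is globally well posed for data of finite energy and conserves $E$ \cite{Ge}. We fix the constant phase by requiring $u-1\in L^6$.

Let $V(y)=f(|y|)e^{i\theta}$ be the planar vortex of degree one for $\eps=1$. For $a\in\H$, let $\psi_a$ be the stream function of the singular ring through $a$ (see Appendix A). Its phase $\Theta_a$ satisfies $r\nabla\Theta_a=-\nabla^\perp\psi_a$ and vanishes at infinity. For $\xi=(\xi_1,\dots,\xi_n)$ with $\xi_i=(r_i,z_i)$, we write
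$$
\rho_i=|x-\xi_i|,\quad\rho=\min_i\rho_i,\quad\Theta_i=\Theta_{\xi_i},\quad\Theta=\sum_i\Theta_i,\quad d(\xi)=\Big(1+\sum_{i\ne j}|\xi_i-\xi_j|^{-2}\Big)^{-1/2}.
$$
Fix $K\ge1$ and let $\Lambda\ge L$ be a parameter. We call $\xi$ \emph{admissible} if $(2K)^{-1}\le r_i\le2K$ and $d(\xi)\ge(2\Lambda)^{-1}$. Let $\chi$ be a smooth cut-off equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and let $\ell=(1000K\Lambda)^{-1}$. The reference field is
$$
U_\xi=Fe^{i\Theta},\qquad F=\prod_iF_i,\qquad F_i=1-\chi(\rho_i/\ell)\big(1-f(\rho_i/\eps)\big).
$$
We measure the distance from $u$ to $U=U_\xi$ by
\begin{multline*}
\delta(u,\xi)^2=\int_{\rho>\eps}|\nabla(u/U)|^2+\frac1{\eps^2}\int(|u|^2-|U|^2)^2\\
+\sum_i\min_{\vartheta\in\R}\int_{\rho_i<2\eps}\Big(|\nabla(u-e^{i\vartheta}U)|^2+\frac{|u-e^{i\vartheta}U|^2}{\eps^2}\Big).
\end{multline*}
The reference field of \cite{JS} is $u^*_{\eps,\xi}=e^{i\Theta}\prod_if(\rho_i/\eps)$. It satisfies $\delta(u^*_{\eps,\xi},\xi)\le\eps\Lambda^C$.

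\subsection{The system of leapfrogging}

Let $\gamma=\lim_{R\to\infty}\big(\int_{B_R}e_1(V)\,dy-\pi\log R\big)$. The Hamiltonian of \cite{JS} is
$$
H(\xi)=\sum_ir_i\Big[\pi\log\frac{r_i}\eps+\gamma+\pi(3\log2-2)\Big]+\pi\sum_{i\ne j}\psi_{\xi_j}(\xi_i).
$$
In the time variable of (GP), the associated system is
\begin{equation}\tag{LF}
\dot a_i=\cV_i(a):=\frac1{\pi r(a_i)}\nabla^\perp_{a_i}H(a).
\end{equation}
Along a solution of (LF) we set
$$
\omega(t)=L+d(a(t))^{-2},\qquad\Gamma(t)=\int_0^t\omega .
$$
Up to a constant, $\omega$ bounds the Lipschitz constant of $\cV$. In the regime of \cite{JS}, $\Gamma$ is comparable to the rescaled time $s=Lt$, and a leapfrogging period has length of order one in $s$.

\subsection{Statement of the main results}

The positive constants $\eps_0,\gamma_0,\sigma_0,C$ below depend only on $n$ and $K$. We always assume that $\eps\le\eps_0$ and that $u$ is an axially symmetric solution of (GP) of finite energy.

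\begin{thm}\label{thm:1}
Let $L\le\Lambda\le\eps^{-\gamma_0}$, and let $a$ solve {\rm(LF)} on $[0,T]$ with
\begin{equation}\label{eq:a}
K^{-1}\le r(a_i(t))\le K,\qquad d(a(t))\ge\Lambda^{-1}.
\end{equation}
Let $\xi^0$ be admissible and set
$$
Y_0=\delta(u(0),\xi^0)^2+\omega(0)^{1/2}|\xi^0-a(0)|+\eps^2\Lambda^C .
$$
If $Y_0e^{C\Gamma(T)}\le\sigma_0$, then for each $t\in[0,T]$ there is an admissible $\xi^t$ such that
$$
\delta(u(t),\xi^t)^2+\omega(t)^{1/2}|\xi^t-a(t)|\le CY_0e^{C\Gamma(t)}.
$$
\end{thm}

Thus, for reference data and $\Lambda=L$, the cores are located up to $\eps^2L^Ce^{C\Gamma}$. The mutual distances need not be comparable to each other or bounded above.

The next statement has the hypotheses of \cite[Theorem 2]{JS}. The norm $\dot W^{-1,1}(\Omega)$ is dual to $\|\nabla\varphi\|_\infty$ on $W^{1,\infty}_0(\Omega)$.

\begin{thm}\label{thm:2}
Let $2/K\le r_0\le K/2$ and $\Omega_0=\{r>r_0/4\}$. Let $a$ solve {\rm(LF)} on $[0,S/L]$, with radii in $[r_0/2,2r_0]$ and mutual distances in $[K^{-1}L^{-1/2},KL^{-1/2}]$. Set
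$$
r_a^s=\Big\|Ju(s/L)-\pi\sum_i\delta_{a_i(s/L)}\Big\|_{\dot W^{-1,1}(\Omega_0)},\qquad\Sigma^0=[E(u(0))-H(a(0))]^+ .
$$
If $(r_a^0L+\Sigma^0+\eps^2L^C)e^{CS}\le\sigma_0$, then
$$
r_a^s\le C\eps+C\Big(\frac{r_a^0L+\Sigma^0}{\sqrt L}+\eps^2L^C\Big)e^{Cs}\qquad\text{for }s\in[0,S].
$$
If instead $u(0)=u^*_{\eps,a(0)}$, then $r_a^s\le C\eps$ for $0\le s\le\min(S,L/C)$.
\end{thm}

In \cite{JS}, $S$ is fixed and the bound contains the term $C_\alpha L^{-1+\alpha}$. We have written the contribution of $r_a^0$ in the form given by Proposition 7 of that paper. The order $\eps$ is optimal, since the Jacobian of a core is spread over a disc of radius $\eps$.

Our last result holds for all times.

\begin{thm}\label{thm:3}
Let $\Lambda=L$, and let $a$ solve {\rm(LF)} on $[0,\infty)$, with \eqref{eq:a} and $|a_i(0)|\le L$. Suppose that there is $T_0$ with $\Gamma(T_0)\le L^{3/4}$ such that, for $t\ge T_0$ and $1\le i<n$,
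\begin{equation}\label{eq:out}
z(a_{i+1})-z(a_i)\ge1,\qquad \frac d{dt}\big(z(a_{i+1})-z(a_i)\big)\ge\frac{\sqrt L}K .
\end{equation}
If $\delta(u(0),a(0))\le\eps^{3/4}$, then for every $t\ge0$ there is an admissible $\xi^t$ such that
$$
\delta(u(t),\xi^t)^2\le\eps^{1.1},\quad|r(\xi^t_i)-r(a_i(t))|\le\eps^{1.1},\quad|z(\xi^t_i)-z(a_i(t))|\le\eps^{1.1}(1+t).
$$
\end{thm}

The hypothesis on $u(0)$ holds in a neighbourhood of the reference field in the energy space. Linear growth of the axial error must be allowed, since a small change of radius changes the speed.

\begin{rem}[Two rings]
Write $H=H_0+I$, where $I=2\pi\psi_{a_1}(a_2)>0$. System (LF) conserves $r_1^2+r_2^2$. Let $H_\infty$ be the value of $H_0$ at equal radii with the same sum of squares. By concavity, $H_\infty-H_0$ is comparable to $L(r_1-r_2)^2$. If $H>H_\infty$, then $I\ge H-H_\infty$ and the rings stay at bounded distance.

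If $H\le H_\infty-1/K$, then $|r_1-r_2|\ge cL^{-1/2}$ at all times. Hence $I\le C\log L$, and the radii vary by $o(1)$. By \eqref{eq:psi}, $(r_1^{-1}\partial_{r_1}-r_2^{-1}\partial_{r_2})I$ has the sign of $r_2-r_1$, as does the same derivative of $H_0$. So the smaller ring is always faster, by at least $c\sqrt L$. Starting from a bounded distance, Theorem \ref{thm:3} applies with $T_0=CL^{-1/2}$ and a larger $K$. It also applies backwards, by the symmetry $u\mapsto\bar u(r,-z,-t)$.

Thus every unbounded two-ring orbit outside a layer around the separatrix is covered for all $t\in\R$. In \cite{JS} these orbits are divided into ``pass through'' and ``attract then repel''. The computation above produces only the first type, but \eqref{eq:out} does not distinguish between them.
\end{rem}

We do not prove that periodic leapfrogging persists beyond $cL$ periods. The formal analysis of \cite{OS} in the plane suggests that radiation eventually destroys it. Our all-time argument uses the fact that sound reflected between separating rings loses energy, and this sign is lost when the rings come back together. We do not claim that the exponents in Theorem \ref{thm:3} are optimal.

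\section{Strategy for the proofs}

As in \cite{JS}, we test the evolution of the Jacobian and control errors by the excess energy. There are two new ingredients. Explicit correctors make the error in the motion law quadratic in $\delta$, up to terms of size $\eps\delta$ and $\eps^2$. A monotonicity formula for localised momenta then controls separating rings.

We take $\gamma_0$ so small that every $\eps\Lambda^C$ which occurs is at most $\sqrt\eps$. We set $\tau=10^{-3}$, $r_*=(8K)^{-1}$ and $\rho_\eps=\rho+\eps$. In a disc $\rho_i\le2\ell$, we write $g=O_*(A)$ if $g$ and those of its derivatives $(\rho\nabla)^\alpha\partial_\xi^\beta g$ that we use are bounded by $(\Lambda+|\log\rho|)^CA$. Here $g$ is regarded as a function of $(x-\xi_i,\xi)$. The letter $\nu$ stands for any quantity bounded by $\Lambda^C\eps(\delta+\eps)$.

\subsection{Excess energy and position of the cores}

\begin{lem}\label{lem:U}
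On admissible configurations, $E(U_\xi)=H(\xi)+O(\eps^2\Lambda^C)$ in $C^1$. Moreover,
$$
\Big|\int\varphi JU_\xi\,dr\,dz-\pi\sum_i\varphi(\xi_i)\Big|\le\min\big(C\eps\|\nabla\varphi\|_\infty,\ \eps^2\Lambda^C\|\nabla\varphi\|_{C^1(\rho<2\ell)}\big).
$$
\end{lem}

For a map $w=1+v_1+iv_2$, write $v=w-1$, $\eta=|w|^2-1$ and $\pp(w)=(\eta-v_1^2)\nabla v_2$. This is a renormalised momentum density in the spirit of \cite{Ma}. From $\eta=2v_1+|v|^2$ we get
\begin{equation}\label{eq:p}
j(w)=\pp(w)+\nabla\big(v_2-v_1v_2-\tfrac13v_2^3\big),\qquad|v||v_1|\le C(|\eta|+|v|^3).
\end{equation}

\begin{lem}\label{lem:cross}
Let $w-1\in L^6$ and $E(w)\le C\delta^2$, with $\delta$ small. Let $Z=r^{-1}\nabla^\perp\psi$ be bounded and $O(|x|^{-3})$ at infinity. Then $|\int Z\cdot j(w)|$ is bounded by each of
$$
C\|Z\|_\infty(\eps\delta^2+\delta^4)\qquad\text{and}\qquad C\|(1+r)Z\|_\infty\,\eps\delta^2+C\|Z\|_{L^\infty(r<r_*)}\,\delta^4 .
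$$
\end{lem}

\begin{prop}\label{prop:coer}
There is $\delta_0>0$ with the following property. If $\xi$ is admissible and $\delta(u,\xi)\le\delta_0$, then $\delta(u,\cdot)$ attains its minimum over the $\ell$-neighbourhood of $\xi$ at some $\bar\xi$, and $|\bar\xi-\xi|\le C\eps\delta(u,\xi)$. Set $\delta=\delta(u,\bar\xi)$, $w=u/U_{\bar\xi}$ and $\Sigma=E(u)-H(\bar\xi)$. Then
$$
C^{-1}\delta^2-\eps^2\Lambda^C\le\Sigma\le C\delta^2+\eps^2\Lambda^C,\qquad\frac12\int_{\rho>2\ell}|\nabla w|^2\le(1+\tau)\Sigma+\eps^2\Lambda^C .
$$
\end{prop}

The \emph{best position} $\bar\xi$ may oscillate quickly in time. We therefore also use the centres of vorticity.

\begin{prop}\label{prop:centre}
In the same situation,
\begin{equation}\label{eq:jac}
\Big\|Ju-\pi\sum_i\delta_{\bar\xi_i}\Big\|_{\dot W^{-1,1}(r>r_*)}\le C\eps(1+\sqrt L\,\delta).
\end{equation}
There are unique \emph{centres} $\xi_i\in B(\bar\xi_i,\ell/2)$ such that $\int(x-\xi_i)\chi(\rho_i/\ell)Ju\,dr\,dz=0$, and
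\begin{equation}\label{eq:mis}
|\xi-\bar\xi|\le C\eps\sqrt L\,\delta+\eps^2\Lambda^C .
\end{equation}
Along a solution of {\rm(GP)}, $\xi$ is $C^1$ in time and $|\dot\xi|\le\Lambda^C$.
\end{prop}

Along a solution we write $\Sigma=E(u)-H(\xi)$, with $\xi$ the centres. By \eqref{eq:mis}, this changes $\Sigma$ only by $\nu$.

\subsection{Time evolution of the Jacobian}

Equation (GP) reads $\partial_tu=iE'(u)$, where $E'(u)=-\Delta u+\eps^{-2}\eta u$ and $\eta=|u|^2-1$. It implies
\begin{equation}\label{eq:laws}
\partial_t\eta=2\dv j,\qquad\partial_tj=2\dv(\nabla u\otimes\nabla u)+\nabla P,\qquad P=\frac{\eta+\eta^2/2}{\eps^2}-\frac{\Delta\eta}2,
\end{equation}
where $(\nabla u\otimes\nabla u)_{kl}=(\partial_ku,\partial_lu)$. We use these laws only in integrated forms whose terms are continuous on the energy space. Those forms extend from regular solutions to all solutions by \cite{Ge}.

A \emph{test field} with velocities $b_i(t)=(b_{i,r},b_{i,z})$ is a smooth, compactly supported field $X=r^{-1}\nabla^\perp\varphi$ with two properties. First, $\|X\|_{C^4}+\|\partial_tX\|_{C^4}\le\Lambda^C$. Second, in $\rho_i\le8\ell$ the function $\varphi$ equals, up to a constant,
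$$
\varphi_i=\tfrac12b_{i,z}(r^2-r_i^2)-b_{i,r}\sqrt{r_ir}\,(z-z_i).
$$
Then $\dv X=0$ and
\begin{equation}\label{eq:X}
X=b_i-\mu_i(x-\xi_i)+O(\Lambda^C\rho_i^2),\qquad\mu_i=\frac{b_{i,r}}{2r_i}.
\end{equation}

\begin{prop}\label{prop:motion}
Suppose that on some time interval $u$ has an admissible best position, with $\delta\le\delta_0$. Let $X$ be a test field and $\bar b=\max_i|b_{i,r}|$. Assume that $X$ is supported in $\{r_*\le r\le1/r_*\}$, or that $\delta^2\le\eps$. Then there is a function $\Pi(t)=O(\nu)$ such that
$$
\dot\Pi=\pi\sum_ir_i\,b_i^\perp\cdot\big(\dot\xi_i-\cV_i(\xi)\big)+\int_{\rho>2\ell}\nabla X:\nabla w\otimes\nabla w+O\big(\sqrt L\,\bar b\,\delta^2+\|\nabla X\|_\infty\delta^4+\nu\big).
$$
\end{prop}

The correctors in $\Pi$ are chosen so that the test field transports the density and phase of $U_\xi$. The same principle underlies the linearised energies of \cite{dPJM,dPJMW}. Here it is applied to the nonlinear equation, in the energy space.

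\subsection{Monotonicity for separating rings}

Let $\Lambda=L$ and $T_1=\eps^{-3/8}$. Fix speeds $c_i$ with $c_1\ge3$, $c_{i+1}\ge c_i+4$ and $c_n\le CL$.

\begin{prop}\label{prop:mono}
Suppose that on $[T_1,T]$ the solution has an admissible best position, with $\delta^2\le\eps^{1.1}$ and $|z_i/t-c_i|\le\frac12$. Suppose also that $\delta(T_1)^2\le\eps^{1.12}$. Set $Q_k(t)=\pi\sum_{i>k}\big(r_i(t)^2-r_i(T_1)^2\big)$. Then, on $[T_1,T]$,
$$
|Q_0|\le\eps^{1.1+\tau/2},\qquad Q_k\ge-\eps^{1.1+\tau/2}\quad(0<k<n).
$$
\end{prop}

The use of such inequalities comes from Martel, Merle and Tsai \cite{MMT}. A one-dimensional weight does not suffice here, because sound also travels transversally. We use a Morawetz functional \cite{Mo} with a self-similar convex weight, in the manner of Graf \cite{Gr}. Away from the axis, symmetry makes the cubic errors integrable in time. On the axis they must be absorbed, so the Hessian of the weight has to be isotropic there.

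Write $A\lessapprox B$ for $A\le L^CB$.

\begin{lem}\label{lem:weight}
Let $0<k<n$ and $t\ge T_1$. There are a gradient field $X(x,t)$, with $q=\dv X$, and a function $0\le\beta(x,t)\lessapprox1/t$ supported in $|x|\lessapprox t$, such that:
\begin{itemize}
\item[(a)] $|\nabla^jX|\lessapprox(t+|x|)^{-j}$ for $0\le j\le3$;
\item[(b)] $\beta\,{\rm Id}\lessapprox\nabla X$ and $|\nabla X|\lessapprox\beta+r(t+|x|)^{-2}$;
\item[(c)] $|\partial_tX|\lessapprox\beta$ and $|\partial_tq|^2+|\partial_t\beta|^2+|\nabla\beta|^2\lessapprox t^{-3}\beta$;
\item[(d)] if $|z_i/t-c_i|\le\frac12$, then in the ball $|x-z_ie_z|\le3t^{1-\tau}$ we have $\beta=0$, and $X-\alpha_ie_z$ is $O(t^{-90})$ in $C^3$. Here $\alpha_i=1$ for $i\le k$ and $\alpha_i=2$ for $i>k$.
\end{itemize}
\end{lem}

\section{Proofs}

\noindent{\bf Proof of Lemma \ref{lem:U}.}
As $\varsigma\to0$,
$$
E(U)=\frac12\int_{\rho>\varsigma}|\nabla\Theta|^2+\int_{\varsigma<\rho<2\ell}\Big[\frac{F^2-1}2|\nabla\Theta|^2+e_\eps(F)\Big]+o(1).
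$$
By \cite[Lemma A.1]{JS}, the first term is $H-\sum_ir_i(\gamma+\pi\log(\varsigma/\eps))+o(1)$. Insert \eqref{eq:loc} in the second. The odd terms integrate to zero. The radial terms give $\sum_ir_i(\gamma+\pi\log(\varsigma/\eps)+\kappa_\eps)$, where $\kappa_\eps=O(\eps^2/\ell^2)$ does not depend on $\xi$. What remains is the integral of $(1-F^2)O_*(1)$, which is $O(\eps^2\Lambda^C)$ in $C^1$.

The difference in the second assertion equals $\frac12\int(1-F^2)\nabla^\perp\varphi\cdot\nabla\Theta\,dr\,dz$. This gives the first bound directly. It gives the second because the leading term is odd.\qed

\pf{Lemma \ref{lem:cross}}
By Sobolev's inequality, $\|v\|_6\le C\delta$. So \eqref{eq:p} gives $\|\pp(w)\|_1\le C(\eps\delta^2+\delta^4)$. The gradient in \eqref{eq:p} does not contribute, and the first bound follows.

For the second bound, normalise $\psi=0$ on the axis and split $\psi$ with the cut-off $\chi(2r/r_*)$. Apply the first bound to the piece near the axis. The other piece $\psi'$ contributes $-2\int\psi'Jw\,dr\,dz$. After a truncation at infinity, Theorem \ref{thm:JSp} applies to it.\qed

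\medskip\noindent{\bf A splitting of $u$.}
Let $M\ge1$ be fixed, $\eps\le R\le M^2\eps$, and let $\delta=\delta(u,\xi)$ be small in terms of $M$. Put $U=U_\xi$, $w=u/U$, $A_i=\{R<\rho_i<2R\}$ and $\delta_R^2=\sum_i\int_{A_i}e_\eps(w)$. By the Poincar\'e inequality, the mean of $w$ on $A_i$ has modulus $1+O(\delta_R)$. Its argument $\vartheta_i$ therefore satisfies $\|w-e^{i\vartheta_i}\|_{L^p(A_i)}\le CR^{2/p}\delta_R$ for $p=2,4$. Define
$$
v^i=\chi(\rho_i/R)(e^{-i\vartheta_i}u-U),\qquad Uw_0=u-\sum_ie^{i\vartheta_i}v^i,\qquad\eta_0=|w_0|^2-1 .
$$
Then $w_0=e^{i\vartheta_i}$ in $\rho_i<R$, and $w_0=w$ in $\rho>2R$. On $A_i$, with $\chi=\chi(\rho_i/R)$,
$$
\eta_0=(1-\chi)(|w|^2-1)-\chi(1-\chi)|w-e^{i\vartheta_i}|^2 .
$$
It follows that
\begin{equation}\label{eq:split}
\int_{\rho<2R}e_\eps(w_0)\le C\delta_R^2,\qquad E(w_0)\le C\delta^2,\qquad\|\nabla v^i\|_2+\eps^{-1}\|v^i\|_2\le CM^C\delta .
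\end{equation}
As in \cite{LM}, we use the identities $j(Uw_0)=F^2|w_0|^2\nabla\Theta+F^2j(w_0)$ and
\begin{multline}\label{eq:LM}
\nabla(Uw_0)\otimes\nabla(Uw_0)=|w_0|^2\nabla U\otimes\nabla U+F^2\nabla w_0\otimes\nabla w_0\\
+2\sym\big(\tfrac14\nabla F^2\otimes\nabla\eta_0+F^2\nabla\Theta\otimes j(w_0)\big).
\end{multline}
Note that $|j(w_0)|\le(1+|\eta_0|)|\nabla w_0|$, $\|\nabla\Theta\|_{L^2(\rho>\eps)}\le C\sqrt L$ and $\|1-F^2\|_2\le C\eps$. For $R=\eps$ these give
\begin{equation}\label{eq:current}
\|j(u)-j(U)-j(w_0)\|_1\le C\eps\sqrt L\,\delta .
\end{equation}

Two remarks will be used repeatedly. Since $j(w_0)=0$ in $\rho<R$, Lemma \ref{lem:cross} applies to fields that are singular in these discs: replace the stream function there by a Lipschitz extension. Also, a field of size $O_*(\eps^2/\rho^2)$ supported in $\rho\le2\ell$ contributes $\nu$ when integrated against $j(w_0)$.

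\pf{Proposition \ref{prop:coer}}
If $|\xi-\xi'|\le\ell$, then $\||U_\xi|^2-|U_{\xi'}|^2\|_2\ge c\min(|\xi-\xi'|,\eps)$. This gives the assertion on $\bar\xi$, which we now rename $\xi$. Let $M$ be large. By the pigeonhole principle, choose $R\in[M\eps,M^2\eps]$ with $\delta_R^2\le C\delta^2/\log M$. In this proof, $o(1)$ denotes quantities that are small when $M$ is large and then $\delta_0$ is small.

\step1{the outer part} By \eqref{eq:LM},
$$
E(Uw_0)-E(U)=\int\frac{F^2}2|\nabla w_0|^2+\frac{F^4\eta_0^2}{4\eps^2}+\frac12(E'(U),U)\eta_0+F^2\nabla\Theta\cdot j(w_0).
$$
The third term is $\nu$ by \eqref{eq:g}. Let $\theta_i$ be the polar angle around $\xi_i$. In $\rho>R$,
$$
F^2\nabla\Theta=\sum_i\Big(\nabla\Theta_i+\frac{r_i}r(F_i^2-1)\nabla\theta_i\Big)+O_*(\eps^2/\rho^2),
$$
and each summand has a stream function. By Lemma \ref{lem:cross}, the last term is $O(\delta^2/M+\delta^4+\nu)$. Hence
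$$
E(Uw_0)-E(U)=\mathcal O+o(1)\delta^2+O(\nu),\qquad\mathcal O:=\int_{\rho>2R}\frac{F^2}2|\nabla w|^2+\frac{(|u|^2-F^2)^2}{4\eps^2}.
$$

\step2{the cores} We use the exact expansion
$$
E(U+v)-E(U)=\int(E'(U),v)+\frac{|\nabla v|^2}2+\frac{F^2-1}{2\eps^2}|v|^2+\frac{(|U+v|^2-F^2)^2}{4\eps^2}.
$$
In $E(u)-E(Uw_0)-\sum_i[E(U+v^i)-E(U)]$ the linear terms cancel. The other terms are supported in the annuli $A_i$, and are $O(\delta_R^2)$.

Near $\xi_i$ we have $U=e^{i\Xi_i}V((x-\xi_i)/\eps)$, with $\nabla\Xi_i=O_*(1)$. Set $\Psi_i(y)=V(y)+(e^{-i\Xi_i}v^i)(\xi_i+\eps y)$. The same expansion holds for the renormalised energy $\mathcal E$ of Appendix B, without the linear term. With \eqref{eq:g} and \eqref{eq:split}, it gives $E(U+v^i)-E(U)=r_i\mathcal E(\Psi_i)+O(\nu)$. By Lemma \ref{lem:U}, we obtain
\begin{equation}\label{eq:N}
\Sigma=\mathcal N+o(1)\delta^2+O(\nu),\qquad\mathcal N:=\mathcal O+\sum_ir_i\mathcal E(\Psi_i).
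\end{equation}
For fixed $M$ we have $\mathcal N\le C\delta^2$, which proves the upper bound on $\Sigma$.

\step3{coercivity} We have $\dd(\Psi_i)\le C\delta$, with $C$ independent of $M$. By Theorem \ref{thm:GPS}, $\mathcal E(\Psi_i)\ge0$, and there are points $y_i$ with
$$
\dd(\Psi_i(\cdot+y_i))^2\le C\min(\mathcal E(\Psi_i),\delta^2)+\eps^2 .
$$
Comparing moduli gives $|y_i|\le C(\delta+\eps)$. Let $\xi_i'=\xi_i+\eps y_i$. The discs $\rho_i<R$ contribute at most $C\sum_i\mathcal E(\Psi_i)+\eps^2\Lambda^C$ to $\delta(u,\xi')^2$. Outside these discs, both $\nabla(U_\xi/U_{\xi'})$ and $(|U_\xi|^2-|U_{\xi'}|^2)/\eps$ have $L^2$ norm at most $C\delta/M+\eps\Lambda^C$. By minimality,
$$
\delta^2\le\delta(u,\xi')^2\le C\mathcal N+o(1)\delta^2+\eps^2\Lambda^C .
$$
With \eqref{eq:N}, this gives $\delta^2\le C\mathcal N+\eps^2\Lambda^C$ and $\mathcal N\le(1+\tau)\Sigma+\eps^2\Lambda^C$. Both remaining claims follow.\qed

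\pf{Proposition \ref{prop:centre}}
Let $X=r^{-1}\nabla^\perp\varphi$ with $\varphi$ supported in $r\ge r_*$. Then $\int\varphi Ju\,dr\,dz=-\frac12\int X\cdot j(u)$. By \eqref{eq:current} and Lemma \ref{lem:cross},
\begin{equation}\label{eq:JJ}
\Big|\int\varphi\,(Ju-JU_{\bar\xi})\,dr\,dz\Big|\le C\eps\sqrt L\,\delta\,\|\nabla\varphi\|_\infty .
\end{equation}
With Lemma \ref{lem:U}, this proves \eqref{eq:jac}. It also shows that the map
$$
\xi_i\mapsto\xi_i+\frac1\pi\int(x-\xi_i)\chi(\rho_i/\ell)Ju\,dr\,dz
$$
has derivative $O(\eps\Lambda^C)$ on $B(\bar\xi_i,\ell/2)$, and takes values within the distance \eqref{eq:mis} of $\bar\xi_i$. So it has a unique fixed point. Finally, \eqref{eq:laws} gives $\frac d{dt}\int\varphi Ju\,dr\,dz=\int\nabla X:\nabla u\otimes\nabla u$. This is continuous in time and bounded by $\Lambda^C$. The implicit function theorem concludes.\qed

\pf{Proposition \ref{prop:motion}}

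\step1{the correctors} Let
$$
\mathsf y(s)=\frac1{sf(s)^2}\int_0^s\sigma^2(f^2)'(\sigma)\,d\sigma .
$$
This function is smooth and odd, and is $O(s^{-1}\log s)$ at infinity, with the corresponding bounds on derivatives. Set
$$
K_i=b_i+2\mu_i(x-\xi_i),\qquad B=\sum_iF_i^2(X-K_i)\cdot\nabla\Theta_i,\qquad Y=\sum_i\mu_i\chi(\rho_i/\ell)\,\eps\,\mathsf y(\rho_i/\eps)\nabla\rho_i ,
$$
and $q=\dv Y$. The leading part of $X-K_i$ is radial by \eqref{eq:X}, so $(X-K_i)\cdot\nabla\Theta_i=O_*(\rho)$. Consequently,
\begin{equation}\label{eq:BY}
\begin{gathered}
|\nabla^kB|\le\Lambda^C\rho_\eps^{1-k}(1+\rho)^{-3}\quad(k=1,2),\qquad\|B\|_2\le\Lambda^C,\\
\|\nabla^kY\|_\infty\le C\bar b\,\eps^{1-k},\qquad\|\nabla^kY\|_2\le C\bar b\,\eps^{2-k}\quad(1\le k\le4).
\end{gathered}
\end{equation}
Normalise $\varphi=0$ on the axis and define
$$
\Pi=\int\varphi Ju\,dr\,dz-\pi\sum_i\varphi(\xi_i)-\frac12\int Y\cdot j(u)+\frac12\int B\eta .
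$$

Each of its three parts is $O(\nu)$. For the first, use Lemma \ref{lem:U} and \eqref{eq:mis}, together with \eqref{eq:JJ}. When $\delta^2\le\eps$, replace \eqref{eq:JJ} by \eqref{eq:current} and the first bound of Lemma \ref{lem:cross}. For the second part, use \eqref{eq:current} and $\int Y\cdot j(U_\xi)=O(\eps^2\Lambda^C)$. For the third, use $\|\eta-(|U_{\bar\xi}|^2-1)\|_2\le\eps\delta$ and $\|1-F^2\|_1\le\eps^2\Lambda^C$.

The same bounds hold with $\varphi,Y,B$ replaced by their time derivatives, because $|\dot\xi|\le\Lambda^C$. The only new term is $\int(\dot\xi_i\cdot\nabla Y)\cdot j(U_\xi)$, whose leading part is odd. Therefore \eqref{eq:laws} gives
\begin{equation}\label{eq:Pi}
\dot\Pi=S(u)+\pi\sum_ir_i\,b_i^\perp\cdot\dot\xi_i+O(\nu),
\end{equation}
where
$$
S(u)=\int\nabla(X+Y):\nabla u\otimes\nabla u+\frac q2P-\nabla B\cdot j(u)=\int(E'(u),\mathcal Au).
$$
Here $\mathcal A=(X+Y)\cdot\nabla+\frac q2-iB$ is antisymmetric. In Steps 2 and 3 we estimate $S(u)$ when $X,Y,B$ are centred at $\bar\xi$, and we write $U=U_{\bar\xi}$.

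\step2{the linear term} Let $h=\mathcal AU+b\cdot\partial_\xi U$. By \eqref{eq:scale}, $h$ vanishes outside the discs $\rho_i\le2\ell$. Inside them,
$$
e^{-i\Theta}h=(X+Y-b_i)\cdot\nabla F+\frac q2F+iF\big(Y\cdot\nabla\Theta+(1-F^2)(X-K_i)\cdot\nabla\Theta_i\big).
$$
The function $\mathsf y$ solves $(\mathsf y-s)f'+\frac f{2s}(s\mathsf y)'=0$. This cancels the leading part of the real term, and we are left with $h=O_*(\eps^2\rho^2/\rho_\eps^3)$. By \eqref{eq:g} and Lemma \ref{lem:U},
\begin{equation}\label{eq:SU}
S(U)=-b\cdot\nabla_\xi E(U_\xi)+\int(E'(U),h)=-\pi\sum_ir_i\,b_i^\perp\cdot\cV_i+O(\eps^2\Lambda^C).
\end{equation}
Write $E'(U)=\mathsf gU$ as in \eqref{eq:g}. The differential of $S$ at $U$ is $v\mapsto\int(\mathcal R,v)$, where
$$
\mathcal R=E''(U)\mathcal AU-\mathcal AE'(U)=E''(U)h-\mathsf gh-U\big((X+Y)\cdot\nabla+b\cdot\partial_\xi\big)\mathsf g .
$$
In the coordinates $(x-\xi_i,\xi)$, the last operator is $(X+Y-b_i)\cdot\nabla+b\cdot\partial_\xi$, which preserves $O_*$ bounds. So $\mathcal R=O_*(1/\rho_\eps)$ in the discs, and $|\mathcal R|\le\Lambda^C(1+\rho)^{-6}$ outside. In particular, $\|\mathcal R\|_2\le\Lambda^C$.

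\step3{the quadratic terms} Use the splitting with $R=\eps$. After rescaling the discs $\rho_i<2\eps$ to unit size, $S$ is there a polynomial functional on $H^1$, with coefficients $O(\bar b+\eps\Lambda^C)$. Hence
$$
S(u)-S(Uw_0)=\sum_i\int(\mathcal R,v^i)+O(\bar b\delta^2+\nu)=O(\bar b\delta^2+\nu).
$$
By \eqref{eq:LM},
$$
S(Uw_0)-S(U)=\int\frac12(\mathcal R,U)\eta_0+Z\cdot j(w_0)+F^2\nabla(X+Y):\nabla w_0\otimes\nabla w_0+\frac{qF^4\eta_0^2}{4\eps^2},
$$
where $Z=F^2\big(2\sym\nabla(X+Y)\,\nabla\Theta-\nabla B\big)$. The coefficient of $\eta_0$ is identified by linearising at $w_0=1$ in a real direction. The first term is $O(\nu)$. The last two add up to $\int_{\rho>2\ell}\nabla X:\nabla w\otimes\nabla w+O(\bar b\delta^2)$.

To treat $Z$, set
$$
Z_i=2\sym\nabla X\,\nabla\Theta_i-\nabla\big((X-K_i)\cdot\nabla\Theta_i\big)=(\nabla\Theta_i\cdot\nabla)X-(X\cdot\nabla+b\cdot\partial_\xi)\nabla\Theta_i .
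$$
This field has the stream function $(X\cdot\nabla+b\cdot\partial_\xi)\psi_{\xi_i}$. It is bounded by $C\|\nabla X\|_\infty\rho_i^{-1}(1+\rho_i)^{-2}$, and by $C\bar b/\rho_i$ near $\xi_i$, where it equals $-2\mu_i\nabla\theta_i+O_*(1)$. The difference $Z-\sum_iZ_i$ is supported in the discs. For $\eps<\rho_i<2\ell$ it equals
$$
\frac{r_i}r\,g_i(\rho_i)\nabla\theta_i+O_*(\eps^2/\rho^2),\qquad g_i=2\mu_i(1-F^2)+2F^2\,\frac{Y\cdot\nabla\rho_i}{\rho_i}=O(\bar b).
$$
Its main part also has a stream function. Lemma \ref{lem:cross} now gives
$$
\int Z\cdot j(w_0)=O(\bar b\delta^2+\|\nabla X\|_\infty\delta^4+\nu).
$$

\step4{change of centre} Add $\sum_i\chi(\rho_i/3\ell)(\bar\varphi_i-\varphi_i)$ to $\varphi$, where $\bar\varphi_i$ is built from $b_i$ and $\bar\xi_i$. This gives a field centred at $\bar\xi$, to which Steps 2 and 3 apply. We compare the two functionals $S$.

The field $X$ changes by $\Lambda^C|\xi-\bar\xi|$ in $C^2$. The field $\nabla B$ changes by $\Lambda^C|\xi-\bar\xi|$ in $L^2$, and by $\Lambda^C|\xi-\bar\xi|/\eps$ in $L^\infty$. Since $E(u)\le CL$, these changes cost $\nu$. So does the change of $\mu_i$.

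It remains to translate $Y$. The derivative of $S$ with respect to this translation is
$$
S'(u)=\int\nabla Y':\nabla u\otimes\nabla u+\tfrac12P\dv Y',
$$
where $Y'$ is a first derivative of $Y$. By \eqref{eq:BY} and \eqref{eq:g},
$$
|S'(U)|=\Big|\int\big(E'(U),Y'\cdot\nabla U+\tfrac12U\dv Y'\big)\Big|\le\Lambda^C .
$$
By \eqref{eq:split} and \eqref{eq:LM}, $\nabla u\otimes\nabla u-\nabla U\otimes\nabla U$ is the sum of a term $O(\delta/\eps)$ in $L^2$ and a term $O(\delta^2)$ in $L^1$. Also $\||u|^2-|U|^2\|_2\le\eps\delta$. So \eqref{eq:BY} gives $|S'(u)-S'(U)|\le C\bar b\delta/\eps$. By \eqref{eq:mis}, the translation costs $O(\sqrt L\,\bar b\delta^2+\nu)$. With \eqref{eq:Pi} and \eqref{eq:SU}, this completes the proof.\qed

\pf{Theorem \ref{thm:1}}
By continuity, it suffices to prove the estimate as long as $\delta\le\delta_0$ and $\omega^{1/2}|\xi-a|$ is less than a small constant. On such an interval, $\xi$ is admissible and $d=d(\xi)$ is comparable to $d(a)$.

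\step1{the excess energy} Take $b_i=\cV_i(\xi)$. Then $\pi\sum_ir_ib_i^\perp\cdot(\dot\xi_i-\cV_i)=\dot\Sigma$, so Proposition \ref{prop:motion} reads
\begin{equation}\label{eq:Sigma}
\frac d{dt}(\Sigma-\Pi)=-\int_{\rho>2\ell}\nabla X:\nabla w\otimes\nabla w+O\big(\sqrt L\,\bar b\delta^2+\|\nabla X\|_\infty\delta^4+\nu\big).
\end{equation}
Let $\chi_*$ be a cut-off with bounded derivatives, compactly supported in $\{r_*\le r\le1/r_*\}$, and equal to $1$ within distance $r_*$ of all the rings. Choose
$$
\varphi=Lr\chi_*+\sum_i\chi(16K\rho_i/d)\big(\varphi_i-L(r-r_i)\big).
$$
By \eqref{eq:V}, $\|\nabla X\|_\infty\le C\omega$ and $\sqrt L\,\bar b\le C\sqrt L/d\le C\omega$. Proposition \ref{prop:coer} and Gronwall's inequality give $\delta(t)^2\le CY_0e^{C\Gamma(t)}$.

\step2{the positions} Let $e$ be a unit vector. Take $\pi r_ib_i^\perp=e$, the other velocities zero, and $\varphi=\chi(16K\rho_i/d)\varphi_i$. Then
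\begin{equation}\label{eq:pos}
e\cdot\big(\dot\xi_i-\cV_i(\xi)\big)=\dot\Pi+O(\omega^{1/2}\delta^2+\nu),\qquad\Pi=O(\nu).
\end{equation}
By \eqref{eq:V}, $|\nabla\cV|\le C\omega$ and $|\dot\omega|\le C\omega^2$. The latter gives $e^{-C\Gamma}\le\omega(t)/\omega(0)\le e^{C\Gamma}$. Gronwall's inequality then yields $\omega^{1/2}|\xi-a|\le CY_0e^{C\Gamma}$. We take $\xi^t=\bar\xi(t)$ and use \eqref{eq:mis}.\qed

\pf{Theorem \ref{thm:2}}
Take $\Lambda=L$. We first show that the hypotheses put $u=u(0)$ within distance $\delta_0$ of a reference field.

\step1{reduction to a disc} Let $\xi$ be given by Theorem \ref{thm:JS}, and let $w^*=ue^{-i\Theta}$. The energy of $w^*$ in $\rho>\eps^{2/3}$ is at most $C\sigma_0$. Choose $R\in[\eps^{2/3},2\eps^{2/3}]$ such that $R\int_{\rho_i=R}e_\eps(w^*)\,d\mathcal H^1\le C\sigma_0$. On this circle, $w^*$ has modulus $1+o(1)$, and its phase has small oscillation.

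Interpolate the modulus over a distance $\eps$, and the phase over a distance $R$. After rescaling and a constant change of phase, this extends $u|_{B(\xi_i,R)}$ to a map $\Psi$ on $B_{\mathsf R}$, $\mathsf R=2R/\eps$. It satisfies $\Psi=e^{i\theta}$ on $\partial B_{\mathsf R}$, and its energy is at most $\pi\log\mathsf R+\gamma+C\sqrt{\sigma_0}$.

\step2{a deformation} Extend every map with these boundary values to $\R^2$ by one fixed radial interpolation to $V$ on $\mathsf R<|y|<\mathsf R+1$. Then $\mathcal E(\Psi)\le C\sqrt{\sigma_0}$. By Theorem \ref{thm:PR}, the heat flow on $B_{\mathsf R}$ carries all such maps to the same critical point. So the sublevel sets of the energy are connected.

We can therefore join $\Psi$, within $\{\mathcal E\le C\sqrt{\sigma_0}\}$, to a modification of $V$ near $\partial B_{\mathsf R}$ for which $\dd=o(1)$. Along the path, $\inf_y\dd(\Psi(\cdot+y))$ is continuous. By Theorem \ref{thm:GPS}, it cannot take values in $(\kappa/2,\kappa)$ when $\sigma_0$ is small. Hence $\dd(\Psi(\cdot+y_i))\le C\sigma_0^{1/4}$ for some $y_i$.

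Since $\Psi=V$ outside $B_{\mathsf R+1}$, this forces $|y_i|\le C\sigma_0^{1/4}\mathsf R$. Together with the bound on $w^*$, it follows that $\delta(u,\xi+\eps y)\le C\sigma_0^{1/4}\le\delta_0$.

\step3{conclusion} Now let $\xi$ denote the centres at time $0$. They lie within $\ell$ of $a(0)$, so their definition gives $|\xi-a(0)|\le Cr_a^0$. Since $|\nabla H|\le CL$, Proposition \ref{prop:coer} gives $\delta^2\le C(\Sigma^0+Lr_a^0)+\eps^2L^C$. Apply Theorem \ref{thm:1} with $\xi^0=\bar\xi$. Here $\omega$ is comparable to $L$, and $Y_0\le C(\Sigma^0+Lr_a^0)+\eps^2L^C$. The claim follows from \eqref{eq:jac} and $\eps\sqrt L\,\delta\le L^{-1/2}\delta^2+\eps^2L^{3/2}$. For the reference data, take $\xi^0=a(0)$, so that $Y_0\le\eps^2L^C$.\qed

\pf{Lemma \ref{lem:weight}}
Let $m=10^5$. For $y\in\R^3$, write $y=(y',z)$ and $r=|y'|$. Define
$$
N(y)=c\int_{S^2}|\zeta\cdot y|\,\zeta_z^m\,d\zeta,
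$$
with $c$ such that $N=|z|$ on the axis. This is a norm, smooth away from $0$, and
$$
D^2N(y)=\frac{2c}{|y|}\int_{\zeta\perp y}\zeta\otimes\zeta\ \zeta_z^m .
$$
So $D^2N$ is comparable to $r^m|y|^{-m-1}$ times the projection onto $y^\perp$.

For $e\in S^1$, let $N_e(y)=N(y',z+e\cdot y')$. Brackets $\langle\cdot\rangle$ denote the average over $e$. Let $G(0)=G'(0)=0$ and
$$
G''(s)=c'\big[(s(1-s))_++((s-c_k-1)(c_k+2-s))_+\big]^m,
$$
with $c'$ such that $G'(1)=1$. Set
$$
\Phi=\langle G(N_e)\rangle,\qquad X=(\nabla\Phi)(x/t),\qquad\beta=t^{-1}\langle G''(N_e)\rangle(x/t).
$$

Property (a) and the second half of (b) follow from
$$
D^2(G\circ N_e)=G''\,\nabla N_e\otimes\nabla N_e+G'D^2N_e .
$$
By homogeneity, $\partial_tX=-t^{-1}\langle G''(N_e)N_e\nabla N_e\rangle$. Since $|G'''|^2\le CG''$, this gives (c). In the balls of (d) we have $G''(N_e)=0$, and $N_e-z-e\cdot y'$ vanishes to order $m+2$ on the axis. This gives (d).

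It remains to show that $\langle G''(N_e)\rangle\,{\rm Id}\lessapprox D^2\Phi$. We may assume $|y|\le CL$. Since $G'(s)\ge c\min(s,1)^{m+1}$ and $\nabla N_e\cdot y=N_e$, we have for each $e$
\begin{equation}\label{eq:hess}
\min\big(G''(N_e),r^m\big)\,{\rm Id}\lessapprox D^2(G\circ N_e).
\end{equation}
Let $A=\max_eG''(N_e)$ and let $C_1$ be a large constant. If $A\le C_1r^m$, average \eqref{eq:hess}.

Suppose that $A>C_1r^m$. The function $(G'')^{1/m}$ is Lipschitz and $|N_e-N_{e'}|\le Cr$, so $\min_eG''(N_e)\ge cA$. Moreover $A\le C|y|^m$, so $r/|y|$ is small. Then $\nabla N_e$ is close to $\pm(e,1)$, and $\langle\nabla N_e\otimes\nabla N_e\rangle\ge c\,{\rm Id}$. Hence $D^2\Phi\ge cA\,{\rm Id}$.\qed

\pf{Proposition \ref{prop:mono}}
Let $X,\beta,\alpha_i$ be as in Lemma \ref{lem:weight}. We also allow $X=\pm e_z$, with $\beta=0$ and $\alpha_i=\pm1$. It suffices to prove that, in each case,
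\begin{equation}\label{eq:goal}
\pi\sum_i\alpha_i\big(r_i(t)^2-r_i(T_1)^2\big)\ge-L^C\eps^{1.1+3\tau/4}.
\end{equation}
Put $\sigma=\eps^{0.55}$ and $\varsigma=t^{1-\tau}$.

\step1{removing the rings} At each time, use the splitting at $\bar\xi$ with $R=\eps$, and set
$$
u^\flat=w_0e^{i\Theta^\flat},\qquad\Theta^\flat=\Big(1-\sum_i\chi(|x-z_ie_z|/\varsigma)\Big)\Theta .
$$
The phase $\Theta$ is single-valued away from the rings. We have $u^\flat=u$ outside the balls $|x-z_ie_z|\le2\varsigma$. By \eqref{eq:Theta}, \eqref{eq:split} and \eqref{eq:current},
\begin{equation}\label{eq:flat}
E(u^\flat)\le C(\delta^2+\varsigma^{-3})\le C\sigma^2,\qquad\|j(u)-j(u^\flat)\|_1\le C\log t .
\end{equation}
In particular, $\|u^\flat-1\|_6\le C\sigma$. By (d), we may replace $u$ by $u^\flat$, at a cost $O(t^{-10})$, in any integral below whose weight is $\beta$ or a derivative of $X$ or $\beta$.

\step2{the functional} Write $u=1+v_1+iv_2$ and $u_1=1+v_1$. A tilde denotes convolution in $\R^3$ with a radial mollifier supported in $B(0,\eps)$. Let $g$ be smooth and compactly supported, with $g(s)=\arcsin s-s$ for $|s|\le\frac12$. For $\kappa=L^{-C}$ to be chosen, define
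$$
\mathcal M=\int X\cdot\pp(u)+\int q\Big[\frac{(\eta-v_1^2)v_2}2+g(\tilde v_2)-\frac{v_2^3}6\Big]-\kappa\int\beta\,\tilde\eta\,\tilde v_2 .
$$
For $u^\flat$, \eqref{eq:p} and $\|\tilde v-v\|_2\le C\eps\sigma$ give
\begin{equation}\label{eq:small}
\|\eta-v_1^2\|_2\le C\eps\sigma,\qquad\|g(\tilde v_2)-v_2^3/6\|_{6/5}\le C\eps\sigma^2 .
\end{equation}
With Hardy's inequality, this shows that $|\mathcal M(u^\flat)|\lessapprox\eps\sigma^2$.

In the $i$-th ball, $\pp(u)-\pp(u^\flat)$ and $j(u)-j(u^\flat)$ differ by the gradient of a compactly supported function. By \eqref{eq:current}, the integral of $e_z\cdot(j(u)-j(u^\flat))$ over this ball is $-\int_{\rho_i<2\ell}r^2JU\,dr\,dz+O(\nu)$. Lemma \ref{lem:U} then gives
\begin{equation}\label{eq:Mval}
\mathcal M=-\pi\sum_i\alpha_ir_i^2+O(\eps^{1.5}).
\end{equation}

For compactly supported $X$, \eqref{eq:p} shows that the first two terms of $\mathcal M$ add up to $\int X\cdot j(u)+\int q(v_2+g(\tilde v_2))$. Using \eqref{eq:laws} and $\partial_tv_2=-\Delta v_1+\eps^{-2}\eta u_1$, we find
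\begin{equation}\label{eq:Mdot}
\dot{\mathcal M}=-2\int\nabla X:\nabla v\otimes\nabla v+\frac12\int|v|^2\Delta q+I_1-\kappa I_2+I_3 .
\end{equation}
Here
$$
I_1=\int q\Big[g'(\tilde v_2)\big(-\Delta\tilde v_1+\eps^{-2}\widetilde{\eta u_1}\big)-\frac{\eta|v|^2}{2\eps^2}\Big],\qquad I_2=\int\beta\Big[2\tilde v_2\dv\tilde j+\tilde\eta\big(-\Delta\tilde v_1+\eps^{-2}\widetilde{\eta u_1}\big)\Big],
$$
and $I_3$ collects the terms where $\partial_t$ falls on $X$, $q$ or $\beta$. All these integrals converge absolutely by (a). So \eqref{eq:Mdot} extends to our $X$ by truncation.

In Steps 3 and 4, the quantities $v,\eta,j$ are those of $u^\flat$, and
$$
\mathcal D=\int\beta\,e_\eps(u^\flat),\qquad\mathcal L=\int\frac{|v|^2}{(t+|x|)^3}.
$$

\step3{estimates on cubes} Tile $\R^3$ by cubes $Q$ of side $\eps$. Let $Q^*$ be the concentric cube of side $5\eps$, and let
$$
\mu_Q=\eps^{-1/2}\big(\|v\|_{L^6(Q^*)}+\|\nabla v\|_{L^2(Q^*)}\big).
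$$
A cube at distance $r$ from the axis has at least $c(1+r/\eps)$ disjoint rotated copies. Therefore
\begin{equation}\label{eq:mu}
\mu_Q\le C\eps^{0.05}(1+r/\eps)^{-1/6}.
\end{equation}

For the following local computation, rescale $Q$ to unit size. Let $\bar v$ be the mean of $v$ on $Q^*$, and set $\bar\eta=|1+\bar v|^2-1$ and $\mathsf G=\|\nabla v\|_{L^2(Q^*)}$. Then $|\bar v|+|\tilde v|\le C\mu_Q$ on $Q$, and
$$
\|v-\bar v\|_{L^6(Q^*)}+\|\eta-\bar\eta\|_{L^2(Q^*)}\le C\mathsf G .
$$
The function $(1+v_1)g'(v_2)-\frac12|v|^2$ vanishes on the unit circle near $u=1$, and its gradient is $O(|v|)$. This is the reason for the choice of $g$. Comparing with its value at $\bar v$, we get
\begin{equation}\label{eq:cube}
\big\|u_1\widetilde{g'(\tilde v_2)}-\tfrac12|v|^2\big\|_{L^2(Q)}\le C\mu_Q(\mathsf G+|\bar\eta|).
\end{equation}
Moreover, on $Q$,
\begin{equation}\label{eq:cube2}
|\tilde j|+|\nabla\tilde v|+|\Delta\tilde v|\le C\mathsf G,\qquad\tilde\eta=\bar\eta+O(\mathsf G),\qquad\widetilde{\eta u_1}=(1+O(\mu_Q))\bar\eta+O(\mathsf G).
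\end{equation}

Return to the original scale. In $I_1$, integrate the Laplacian by parts, and move the mollifier from $\eta u_1$ to $qg'(\tilde v_2)$. The terms containing $\nabla q$, including the commutator with the mollifier, are $\lessapprox t^{-3/2}\sigma^3$. This uses (a), H\"older's inequality and $|g'(s)|\le Cs^2$. The other terms are bounded by $C\sum_Q\mu_Q\sup_Q|q|\int_{Q^*}e_\eps(u^\flat)$, by \eqref{eq:cube} and $|g''(s)|\le C|s|$. The weight $\beta$ varies by $\lessapprox\eps t^{-2}$ on $Q^*$. So (b) and \eqref{eq:mu} give
$$
|I_1|\lessapprox\eps^{0.05}\mathcal D+t^{-7/6}\sigma^2 .
$$

In $I_2$, integrate the divergence by parts. By (c), $|\nabla\beta||\tilde j||\tilde v|\le\beta|\tilde j|^2+L^C(t+|x|)^{-3}|\tilde v|^2$. Then \eqref{eq:cube2} gives
$$
I_2\ge\frac1C\int\beta\frac{\eta^2}{\eps^2}-C\int\beta|\nabla v|^2-L^C(\mathcal L+t^{-2}\sigma^2).
$$

For $I_3$, Sobolev's inequality and (c) give
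$$
\int\beta|v|^6\le\|\sqrt\beta\,v\|_6^2\|v\|_6^4\lessapprox\sigma^4(\mathcal D+\mathcal L).
$$
Since $\sigma^2\le\eps$, \eqref{eq:p} yields $\int\beta(\eta-v_1^2)^2\lessapprox\eps^2(\mathcal D+\mathcal L)$. Now use (c), the Cauchy--Schwarz inequality, \eqref{eq:small} and $\|\partial_tq\|_6\lessapprox t^{-3/2}$. We obtain
$$
|I_3|\lessapprox\eps\mathcal D+\mathcal L+t^{-3/2}\sigma^2 .
$$

By (b), we can choose $\kappa=L^{-C}$ so that the first term of \eqref{eq:Mdot}, together with $-\kappa I_2$, absorbs all the multiples of $\mathcal D$. Thus
\begin{equation}\label{eq:Mfin}
\dot{\mathcal M}\le L^C(\mathcal L+t^{-7/6}\sigma^2).
\end{equation}

\step4{low frequencies} We claim that $\int_{T_1}^T\mathcal L\,dt\lessapprox\eps^{1.1+3\tau/4}$. With \eqref{eq:Mval} and \eqref{eq:Mfin}, this proves \eqref{eq:goal}.

Since $|v_1|\le|\eta|+|v|^2$, the contribution of $v_1$ to $\mathcal L$ is $O(t^{-2}\eps\sigma^2)$. Let $k_0(t)=t^{-1+\tau}$. The frequencies $|k|>k_0(t)$ of $v_2$ contribute at most $Ct^{-3}k_0^{-2}\sigma^2=Ct^{-1-2\tau}\sigma^2$. The integral of this quantity is $O(\eps^{3\tau/4}\sigma^2)$.

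For the remaining frequencies we regard \eqref{eq:laws} as a linear wave system with a quadrupole source, as in Lighthill's analogy \cite{Li}. Let $\mathsf J$ be the longitudinal part of the Fourier transform of $j(u)$, and let $\mathsf n$ be the Fourier transform of $|u|^2-1$. Both refer to the true solution. Since $E(u)\le CL$,
$$
\partial_t\mathsf n=2i|k|\mathsf J,\qquad\partial_t\mathsf J=i|k|\big(\eps^{-2}+\tfrac12|k|^2\big)\mathsf n+O(L|k|).
$$
So the quantity $\mathsf Z=\big(|\mathsf J|^2+\frac12(\eps^{-2}+\frac12|k|^2)|\mathsf n|^2\big)^{1/2}$ satisfies $\mathsf Z(k,t)\le\mathsf Z(k,T_1)+CL|k|t$. Apply \eqref{eq:p} to $u^\flat$, and use \eqref{eq:flat} and $\|\pp(u^\flat)\|_1\le1$. We find
$$
|\hat v_2(k,t)|\le\frac{\mathsf Z(k,T_1)}{|k|}+C\Big(Lt+\frac{\log t}{|k|}\Big)+|\hat h(k,t)|,\qquad h=v_1v_2+\tfrac13v_2^3,\quad\|h\|_2\le C\eps\sigma .
$$
Split the low frequency part of $v_2$ into three pieces accordingly. By Plancherel's theorem, the last two contribute at most $C(L^2t^{-4+3\tau}+t^{-3}\eps^2\sigma^2)$ to $\mathcal L$. The integral of this quantity is less than $\eps^{1.12}$.

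For the first piece, let $\lambda$ be dyadic, and let $A_\lambda$ be the $L^2$ norm of $\mathsf Z(\cdot,T_1)$ on $\{\lambda\le|k|<2\lambda,\ |k|\le k_0(T_1)\}$. We have $\|1-F^2\|_1\le\eps^2L^C$, and \eqref{eq:flat} holds at time $T_1$. Hence
$$
\sum_\lambda A_\lambda^2\lessapprox E(u^\flat(T_1))+k_0(T_1)^3\lessapprox\eps^{1.12}.
$$
The block of frequency $\lambda$ has $L^2$ norm at most $CA_\lambda/\lambda$. By Bernstein's inequality, its $L^{12}$ norm is at most $C\lambda^{1/4}A_\lambda$. Its norm in $L^2((t+|x|)^{-3})$ is therefore at most
$$
Ct^{-1/2}\min\big((\lambda t)^{-1},(\lambda t)^{1/4}\big)A_\lambda .
$$
By Schur's test, the first piece contributes at most $C\sum_\lambda A_\lambda^2$ to $\int\mathcal L\,dt$. This proves the claim.\qed

\pf{Theorem \ref{thm:3}}

\step1{the interaction} Apply Theorem \ref{thm:1} up to the time $T_0+L^{-1/4}$, at which $\Gamma\le CL^{3/4}$. On this interval, $\delta^2+|\xi-a|\le\eps^{3/2-o(1)}$. Shift time so that the interval ends at $t=1$. Then $|z(a_i(1))|\le CL$. For $t\ge1$, the axial gaps of $a$ are at least
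$$
D(t)=K^{-1}\big(L^{1/4}+\sqrt L\,(t-1)\big).
$$
By \eqref{eq:far}, the radii converge, with $|r(a_i(t))-r(a_i(\infty))|\le CL^{-1/2}D^{-3}$. So the speeds converge to limits $c_i$ as in Proposition \ref{prop:mono}, and
\begin{equation}\label{eq:lin}
|z(a_i)-c_it|\le CL,\qquad|\cV_{i,z}(a)-z(a_i)/t|\le CL/t .
\end{equation}

\step2{from $t=1$ to $T_1$} We work on a subinterval on which $\delta^2\le\eps^{1.1}$ and $|\xi-a|\le\eps^{1/2}$. Let $\chi_\tau$ be a cut-off equal to $1$ near $0$ and supported in $[0,\frac13]$, such that $|s\chi_\tau'|+|s^2\chi_\tau''|$ is less than a small multiple of $\tau$. We use \eqref{eq:Sigma} with
$$
\varphi=\frac{r^2}2\,\chi_\tau\Big(\frac{|x|}{L^2t}\Big)\Big[\frac zt+\sum_i\chi_\tau\Big(\frac{|x-z_ie_z|}D\Big)\Big(\cV_{i,z}(\xi)-\frac zt\Big)\Big]+\sum_i\chi(\rho_i/r_*)\varphi_i^{\rm rad}.
$$
Here $\varphi_i^{\rm rad}$ is the function $\varphi_i$ built from the velocity $(\cV_{i,r}(\xi),0)$.

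The stream function $r^2z/2t$ gives the field $(-r/2t,z/t)$, whose least rate of strain is $-1/2t$. Write $\cV_{i,z}-z/t=(\cV_{i,z}-z_i/t)-(z-z_i)/t$, and use \eqref{eq:lin} and \eqref{eq:far}. This gives
$$
\sym\nabla X\ge-\frac{1+\tau}{2t}-C\mathsf a(t),\qquad\sqrt L\,\bar b\le C\mathsf a(t),\qquad\mathsf a=\frac L{tD}+\frac{L\eps^{1/2}}D+\frac{\sqrt L}{D^4}.
$$
Note that $\int_1^{T_1}\mathsf a\le C\sqrt L\log L=o(L)$. Let $\Sigma'=\Sigma-\Pi+\eps^2L^C$, which is comparable to $\delta^2+\eps^2L^C$. The last inequality of Proposition \ref{prop:coer}, with $\nu\le\tau\Sigma'/t+t\eps^2L^C$, gives
$$
\dot\Sigma'\le\Big(\frac{1+5\tau}t+C\mathsf a\Big)\Sigma'+t\eps^2L^C .
$$
Hence, for $t\le T_1$,
$$
\delta^2\le\eps^{-o(1)}\,t^{1+5\tau}(\eps^{3/2}+\eps^2t)\le\eps^{1.122}.
$$

Let $y_r$ and $y_z$ be the radial and axial components of $\xi-a$. For $y_z$ we use \eqref{eq:pos}. For $y_r$ we apply Proposition \ref{prop:motion} with $\varphi=(2\pi r_i)^{-1}r^2\chi(6|x-z_ie_z|/D)$, for which $\bar b=0$ and $\|\nabla X\|_\infty\le C/D$. By \eqref{eq:far},
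\begin{equation}\label{eq:y}
\begin{aligned}
|y_r(t)|&\le\eps^{1.121}+C\int_1^t\big(D^{-4}|y_r|+D^{-5}|y_z|\big),\\
|y_z(t)|&\le\eps^{1.121}t+C\int_1^t\big(L|y_r|+D^{-4}|y_z|\big).
\end{aligned}
\end{equation}
The integrals over $[1,\infty)$ of $D^{-4}$, $tD^{-5}$ and $L(t-1)D^{-5}$ are all $o(1)$. So $|y_r|\le\eps^{1.12}$ and $|y_z|\le\eps^{1.12}t$. By continuity, all these bounds hold up to $T_1$.

\step3{after $T_1$} We work on an interval $[T_1,T]$ on which $\delta^2$, $|y_r|$ and $|y_z|/t$ are at most $\eps^{1.1}$. By \eqref{eq:lin}, Proposition \ref{prop:mono} applies. Let $c(r)$ be the self-induced speed in \eqref{eq:V}, and put $\bar c_i=c(r_i(T_1))=c_i+o(1)$. The derivative of the self-energy of a ring with respect to $\pi r^2$ is $c(r)/2$, and the interaction energy is $O(t^{-3})$. Conservation of $E$ and summation by parts give
$$
\Sigma(T_1)-\Sigma(t)=\frac{\bar c_1}2Q_0+\sum_{k=1}^{n-1}\frac{\bar c_{k+1}-\bar c_k}2\,Q_k+O\big(L\eps^{2.2}+T_1^{-3}\big).
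$$
The coefficients in the sum lie between $1$ and $CL$. Proposition \ref{prop:mono} therefore yields
$$
\Sigma(t)+\sum_k|Q_k(t)|\le\eps^{1.1+\tau/3}.
$$
By Proposition \ref{prop:coer} and Step 1, $\delta^2+|y_r|\le C\eps^{1.1+\tau/3}$. Then \eqref{eq:pos} and \eqref{eq:far} give $|y_z|\le\eps^{1.1+\tau/4}t$, as in \eqref{eq:y}. These bounds are strictly better than those assumed, so they hold for all $t\ge T_1$. We take $\xi^t=\bar\xi(t)$, use \eqref{eq:mis}, and undo the shift of time.\qed

\appendix
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\section{The field of a circular filament}

The stream function $\psi_a$ equals $rA_a$ in the notation of \cite[Appendix A]{JS}. Explicitly,
\begin{equation}\label{eq:psi}
\psi_a(x)=\sqrt{r\,r(a)}\ \mathcal G\Big(\frac{|x-a|^2}{r\,r(a)}\Big),\qquad\mathcal G(s)=\int_0^\pi\frac{\cos\vartheta\,d\vartheta}{\sqrt{s+2-2\cos\vartheta}},\qquad\mathcal G>0>\mathcal G' .
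\end{equation}
At infinity, $\mathcal G(s)=O(s^{-3/2})$. Near $0$, $\mathcal G=\mathcal G_1\log s+\mathcal G_2$, with $\mathcal G_1,\mathcal G_2$ analytic, $\mathcal G_1(0)=-\frac12$ and $\mathcal G_2(0)=3\log2-2$. The profile $f$ extends to a smooth odd function with $f'(0)>0$, and $1-f(s)=\frac1{2s^2}+O(s^{-4})$ at infinity \cite{HH}. These expansions may be differentiated. They have the following consequences for admissible $\xi$.

For $k\ge1$, and also for $k=0$ far from the ring,
\begin{equation}\label{eq:Theta}
|\nabla^k\Theta_i|\le C_k\,\rho_i^{-k}(1+\rho_i)^{-2}.
\end{equation}
In the disc $\rho_i\le2\ell$,
\begin{equation}\label{eq:loc}
\Theta=\theta_i+\Xi_i,\qquad\nabla\Xi_i=O_*(1),\qquad r|\nabla\Theta|^2=\frac{r_i}{\rho_i^2}+(\text{odd in }x-\xi_i)+O_*(1).
\end{equation}
Since $\Delta\Theta=0$ off the rings, $E'(U)=\mathsf gU$ with
$$
\mathsf g=|\nabla\Theta|^2-\frac{\Delta F}F+\frac{F^2-1}{\eps^2}-2i\,\frac{\nabla F\cdot\nabla\Theta}F .
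$$
The equation for $f$ cancels the leading terms, so that
\begin{equation}\label{eq:g}
\mathsf g=O_*(1/\rho)\ \text{ for }\rho\le2\ell,\qquad\mathsf g=|\nabla\Theta|^2\ \text{ for }\rho>2\ell,\qquad\|E'(U)\|_2\le\Lambda^C .
\end{equation}
The phase $\Theta_a(x)$ is invariant under simultaneous dilations and axial translations of $x$ and $a$. Hence
\begin{equation}\label{eq:scale}
b_i\cdot\partial_{\xi_i}\Theta_i=-\Big(b_i+\frac{b_{i,r}}{r_i}(x-\xi_i)\Big)\cdot\nabla\Theta_i .
\end{equation}
Let $c(r)=r^{-1}\big(\log(r/\eps)+\gamma/\pi+3\log2-1\big)$. Then
\begin{equation}\label{eq:V}
\cV_i=c(r_i)e_z+\mathcal W_i,\qquad|\mathcal W_i|\le C/d,\qquad|\nabla\mathcal W_i|\le C/d^2 .
\end{equation}
If the axial gaps are at least $D\ge1$, then
\begin{equation}\label{eq:far}
|\mathcal W_{i,z}|\le CD^{-3},\qquad|\mathcal W_{i,r}|\le CD^{-4}.
\end{equation}
Derivatives with respect to the radii obey the same bounds, and derivatives with respect to the heights gain a factor $D^{-1}$.

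\section{Results from the literature}

For $\Psi:\R^2\to\mathbb C$ with $\Psi-V\in H^1$ compactly supported, let $\mathcal E(\Psi)=\int_{\R^2}(e_1(\Psi)-e_1(V))\,dy$. Set
$$
\dd(\Psi)^2=\int_{|y|>1}|\nabla(\Psi/V)|^2dy+\int_{\R^2}(|\Psi|^2-|V|^2)^2dy+\min_\vartheta\|\Psi-e^{i\vartheta}V\|^2_{H^1(B_2)}.
$$

\begin{thm}[{\cite[Theorem 1]{GPS}}]\label{thm:GPS}
There is $\kappa>0$ such that $\mathcal E(\Psi)\ge\kappa\inf_y\dd(\Psi(\cdot+y))^2$ whenever $\inf_y\dd(\Psi(\cdot+y))<\kappa$.
\end{thm}

The statement in \cite{GPS} uses the squared norm $\int|\nabla(\psi\bar V)|^2+(1-|V|^2)|\nabla\psi|^2$. This is equivalent to $\|\psi\|_{H^1(B_2)}^2+\int_{|y|>1}|\nabla(\psi/V)|^2$, because by Hardy's inequality each of them controls $\int(1+|y|)^{-4}|\psi|^2$.

\begin{thm}[{\cite[Theorem 1.1]{JSp1}, in the form of \cite[Theorem B.2]{JS}}]\label{thm:JSp}
Let $\Omega\subset\R^2$ be a bounded domain and $\mathsf E=\int_\Omega e_\eps(w)\,dr\,dz<\pi L$. Then $\|Jw\|_{\dot W^{-1,1}(\Omega)}\le C\eps\,\mathsf E\,e^{\mathsf E/\pi}$, with an absolute constant $C$.
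\end{thm}

\begin{thm}[{\cite[Theorem 10.2]{PR}}]\label{thm:PR}
For $\mathsf R$ large, $\int_{B_{\mathsf R}}e_1(\Psi)\,dy$ has only one critical point with $\Psi=e^{i\theta}$ on $\partial B_{\mathsf R}$.
\end{thm}

\begin{thm}[{\cite[Proposition 1 and Step 7 of its proof]{JS}}]\label{thm:JS}
In the setting of Theorem \ref{thm:2}, let $r_a^0L+\Sigma^0\le\sigma_0$, with $\sigma_0$ small and $\eps$ small in terms of $\sigma_0$. Then there is $\xi$ with $|\xi-a(0)|\le C\sigma_0/L$ such that $u=u(0)$ satisfies
$$
\int_{\rho>\eps^{2/3}}e_\eps(|u|)+\Big|\frac{j(u)}{|u|}-\nabla\Theta\Big|^2\le C\sigma_0,\qquad\int_{\rho_i<\eps^{2/3}}e_\eps(u)\,dr\,dz\le\frac\pi3L+\gamma+C\sigma_0 .
$$
\end{thm}

\end{document}
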